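\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{pro}[lemm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\CH}{{\mathbb C}\mathbf{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\UM}{\mathbb{U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Positive mass for Einstein fillings]{Positive mass and rigidity at
infinity for nonpositively curved Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Einstein manifold with negative scalar curvature, nonpositive
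sectional curvature and positive injectivity radius has the least
volume-renormalized mass among the manifolds which are asymptotic to it, map
onto it, and have no smaller scalar curvature. In negative curvature it is the
only minimizer. This holds in every dimension at least three, without spin,
K\"ahler or symmetry assumption. It applies in particular to the Einstein
deformations of the complex, quaternionic and octonionic hyperbolic spaces.
\end{abstract}

\maketitle

\section*{Introduction.}

{\flushleft\it Motivations}. -- M.~Herzlich \cite{He} and H.~Boualem and
M.~Herzlich \cite{BH} showed that a K\"ahler metric on the ball which tends fast
enough to the complex hyperbolic one, and has no smaller scalar curvature, is
complex hyperbolic. This followed the real hyperbolic results of \cite{MO,AD},
and led to the K\"ahlerian positive mass theorem of \cite{MM}. A question behind
\cite{BH} is a global one. The Einstein metrics of C.~R.~Graham and J.~Lee
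\cite{GL} and of O.~Biquard \cite{Bi} fill all the structures at infinity close
to the standard ones, and are locally unique. What singles them out among
{\sl all} fillings? Spinors give little information here, because these metrics
have in general no special holonomy. We give a variational answer.

\medskip

{\flushleft\it Notations}. -- A {\sl model} is a connected, complete,
noncompact manifold $(X,g_0)$ of dimension $n\geq3$, with positive injectivity
radius, sectional curvature $K\leq0$, and $\Ric=-\lambda g_0$ for a constant
$\lambda>0$. Its curvature is then bounded, with all its derivatives. We fix a
smooth proper function $r\geq0$ on $X$ with $|\nabla r|\leq1$ and bounded Hessian
\cite{Ta}, and put $\chi_t=\chi_*(r-t)$, where $\chi_*$ is smooth,
nonincreasing, equal to $1$ on $\RM_-$ and to $0$ on $[1,\infty)$.

A connected complete manifold $(M,g)$ is {\sl asymptotic} to $X$ if
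\begin{enumerate}
\item[{\bf(i)}] there is a smooth map $f_0:M\to X$ which is a diffeomorphism
between the complements of two compact sets;
\item[{\bf(ii)}] these complements being identified, the tensors $h=g-g_0$,
$\nabla h$ and $\nabla^2h$ are square integrable and tend to zero at infinity.
\end{enumerate}
If $X$ is simply connected, it is contractible, so that any identification of
the ends extends: (i) then puts no restriction on the compact part of $M$. If
$X$ is asymptotically complex hyperbolic of complex dimension $m$, any
exponential decay of order greater than $m$ gives (ii).

We also write $r,\chi_t$ for $r\circ f_0,\chi_t\circ f_0$. With
$\UM(h)=\dv h-d\tr h$, computed for $g_0$, the {\sl mass} of $g$ is
\[
\mass(g)=\lim_{t\to\infty}\Big[-\int_X\UM(h)(\nabla\chi_t)\,dv_0
+2\lambda\Big(\int_M\chi_t\,dv_g-\int_X\chi_t\,dv_0\Big)\Big].
\]
In the conformally compact case this is the volume-renormalized mass of M.~Dahl,
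K.~Kr\"oncke and S.~McCormick \cite{DKM}. When $\nabla h$ is integrable, it is
$2\lambda$ times the difference of the volumes. The volume term is necessary:
$\CH^m$ has no static potential for $m\geq2$, so that its scalar curvature can
be increased on a compact set \cite{Co}.

\medskip

{\flushleft\bf Theorem}. {\sl Let $g_0$ be a negatively curved, asymptotically
complex hyperbolic Einstein metric on the ball, for instance $\CH^m$ or one of
Biquard's small deformations of it. Any Riemannian manifold $(M,g)$ asymptotic
to it with $\Scal_g\geq\Scal_{g_0}$ has nonnegative mass, and the mass vanishes
only if $g$ is isometric to $g_0$.}

\medskip

The proof uses neither the structure at infinity nor the topology of the ball,
and it gives the following.

\medskip

{\flushleft\bf Theorem} (general version). {\sl Let $(M,g)$ be asymptotic to a
model $X$, with $\Scal_g\geq-n\lambda$. Then $\mass(g)$ exists in $[0,+\infty]$.
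If $K<0$ on $X$ and $\mass(g)=0$, then $f_0$ is homotopic to an isometry.}

\medskip

Besides the metrics of \cite{GL,Bi} close to the four hyperbolic geometries,
the models include the convex cocompact locally symmetric spaces of rank one and
infinite volume, the Einstein symmetric spaces of noncompact type, and the
Damek--Ricci spaces.

\medskip

{\flushleft\bf Corollary}. {\sl Let $(M,g)$ be asymptotic to a model $X$ with
$K<0$. Then $M$ is isometric to $X$ in each of the following cases.
\begin{enumerate}
\item[{\bf(a)}] $M$ and $X$ are simply connected, $\Ric_g=-\lambda g$, and $g$
has nonpositive sectional curvature.
\item[{\bf(b)}] $X$ is oriented and self-dual of dimension $4$, $M=X$ and $f_0$
is the identity, and $\Ric_g=-\lambda g$.
\item[{\bf(c)}] $X$ is K\"ahler with form $\omega_0$, $g$ is almost K\"ahler with
form $f_0^*\omega_0+d\alpha$, the map $f_0$ has degree one, $\alpha$ and
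$\nabla h$ are integrable, and $\Scal_g\geq-n\lambda$.
\end{enumerate}}

\medskip

{\flushleft\it Remarks}.
1.-- Case (c) contains the theorem of \cite{BH} on the ball when the second
derivatives decay as well: $\alpha$ is obtained by radial integration from
infinity. It needs neither an integrable complex structure nor a symmetric
model. Case (b) makes no assumption on the sectional curvature of $g$. For
$\CH^2$, uniqueness was obtained by Y.~Rollin \cite{Ro} through Seiberg--Witten
theory; (b) also covers the non-K\"ahler self-dual metrics of \cite{Hit} which
are close to $\CH^2$. We do {\sl not} prove uniqueness among all Einstein
fillings in general, only that any other one has strictly larger mass.

2.-- Positivity of this mass is known near stable, integrable
Poincar\'e--Einstein metrics \cite{DKM}, and in dimension $3$ with round infinity
\cite{BC,DKM,KOP}. The compact counterpart is R.~Schoen's volume conjecture
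\cite{Sc}. See \cite{BCG} for hyperbolic manifolds under a Ricci bound,
\cite{Le} for complex hyperbolic surfaces, and \cite{OA} for a non-sharp bound
in all dimensions. In \cite{RV}, positivity with round infinity is reduced to a
volume comparison on closed manifolds. Most models cover no closed manifold, and
we work on $M$ itself.

3.-- We deform $f_0$ so as to minimize the integral of the {\sl trace norm} of
its differential. The orthogonal part of the differential is then a
divergence-free frame, whose Bochner formula involves only the scalar curvature
of $M$ and bounds the Jacobian. Such minimizers may be discontinuous, but a
suitable superharmonic weight makes them Lipschitz without spoiling the bound.
Expressing scalar curvature through a frame in a special gauge is an idea of
J.~Nester \cite{Ne}; see also \cite{Hi}. The sign in Lemma \ref{lem:frame} is
the one J.~Milnor found for three-dimensional Lie groups \cite{Mi}. Schatten
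norms of differentials are used in \cite{DU}, and Lemma \ref{lem:key} is a
weighted form of the Eells--Sampson inequality \cite{ES}, proved by varying the
domain as in \cite{KS}.

\medskip

{\flushleft\it Contents of the note}. Section 1 contains the Bochner formula.
The maps are constructed in section 2. In section 3 we show that they carry no
volume in from infinity, which gives the inequality. Section 4 treats the
equality case and the Corollary.

\section{The polar frame and its Bochner formula}

We embed $X$, or its universal cover $\widetilde X$, isometrically in a Euclidean
space; all our maps will have locally bounded image. For a map $f$ from an open
set of $M$ to $X$ we write $A=df$. We denote by $\sigma_1,\dots,\sigma_n$ its
singular values, and put
\[
|A|_1=\sum\sigma_i,\qquad J=\prod\sigma_i,\qquad
Q=\sum_{i\neq j}|K_{ij}|\,\sigma_i\sigma_j,
\]
where $K_{ij}$ are the sectional curvatures of $X$ in an orthonormal eigenbasis
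of $AA^T$. The Euclidean norm is $|\cdot|$ and the operator norm is $\|\cdot\|$.
The Einstein condition reads $\sum_j|K_{ij}|=\lambda$, so that the
arithmetic--geometric inequality gives
\begin{equation}\label{eq:amgm}
Q\geq n\lambda J^{2/n}.
\end{equation}
For a section $U$ of $\mathrm{Hom}(TM,f^*TX)$ we let
$\dv U=\sum(\nabla_{e_i}U)e_i$.

\begin{lemm}\label{lem:frame}
Let $f\in H^1$, and let $R\in H^1\cap L^\infty$ be a section of
$\mathrm{Hom}(TM,f^*TX)$ such that $S=R^TA$ is symmetric. Let
$\Theta\in H^1\cap L^\infty$ be nonnegative with compact support. Assume that
$R$ is an isometry and $S>0$ almost everywhere on $\{\Theta>0\}$. Then, with
$V=R^T\dv R$,
\[
\int\Theta\,(\Scal_g+Q)\ \leq\ \int\Theta|V|^2+2\la V,\nabla\Theta\ra .
\]
\end{lemm}

\begin{proof}
A vector field $Y\in H^1\cap L^\infty$ satisfies, by approximation,
\[
\int\Theta\big(\tr(\nabla Y\circ\nabla Y)-(\dv Y)^2+\Ric(Y,Y)\big)
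=-\int\la\nabla\Theta,\nabla_YY-(\dv Y)Y\ra .
\]
We sum this over the Euclidean components $R^\alpha$ of $R$, and compute almost
everywhere on $\{\Theta>0\}$. There $\sum R^\alpha\otimes R^\alpha=g$. Hence the
Ricci terms add up to $\Scal_g$, and $\sum\nabla_{R^\alpha}R^\alpha=-V$, so that
the right-hand side becomes $2\int\la V,\nabla\Theta\ra$.

Let $(e_i)$ diagonalize $S$. The part of $(\nabla_iR)e_j$ normal to $X$ is
$\sigma_i\,\mathrm{II}(Re_i,Re_j)$, and by the Gauss equation these parts
contribute $Q$ to the left-hand side. The tangential parts contribute
$\sum a_{ijk}a_{jik}-|V|^2$, where $a_{ijk}=\la(\nabla_iR)e_j,Re_k\ra$ is skew in
$j,k$. It remains to see that $\sum a_{ijk}a_{jik}\geq0$.

The terms with a repeated index are squares or vanish. Three distinct indices,
say $1,2,3$, contribute $-2(a_1a_2+a_2a_3+a_3a_1)$, where $a_1=a_{123}$,
$a_2=a_{231}$, $a_3=a_{312}$. The symmetry of $S$ means that
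$\sum df^\alpha\wedge R^\alpha=0$. Differentiating gives
$\sum df^\alpha\wedge dR^\alpha=0$, that is
\[
\sigma_1(a_2+a_3)+\sigma_2(a_3+a_1)+\sigma_3(a_1+a_2)=0 .
\]
So two of the brackets, say the first two, have a nonpositive product, and
\[
a_1a_2+a_2a_3+a_3a_1=(a_2+a_3)(a_3+a_1)-a_3^2\leq0. \qedhere
\]
\end{proof}

We shall often compare two homotopic maps $f,\phi$. After lifting the homotopy to
$\widetilde X$, the vector $\xi=\log_f\phi=\exp_f^{-1}\phi$ is a well defined
section of $f^*TX$. Put $\ell(s)=\min(s^2,s)$.

\begin{lemm}\label{lem:log}
One has $\nabla\xi=T\,d\phi-HA$, where $\|T\|\leq1$, $H$ is symmetric, $H\geq I$,
and $\tr H-n\geq c(\lambda)\,\ell(|\xi|)$ with $c(\lambda)>0$.
\end{lemm}

\begin{proof}
Here $T$ is the inverse of $d\exp_f$ and $H$ is the Hessian at $f$ of half the
squared distance to $\phi$. All but the last assertion follow from $K\leq0$. The
shape operator of the spheres of radius $s$ is $I/s+E$ with $E\geq0$. By the
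Riccati equation, $y=\tr E+1/s$ satisfies $y'\geq\lambda-y^2$. So, for
$s=|\xi|$, we get $\tr H-n=sy-1\geq\sqrt\lambda s\coth(\sqrt\lambda s)-1$.
\end{proof}

Along the geodesic from $\phi$ to $f$, $T$ is parallel transport up to
$O(|\xi|^2)$, and exactly so on the tangent direction; also $H\xi=\xi$. For any
$U$,
\begin{equation}\label{eq:gap}
|d\phi|_1-\la U,A\ra-\la U,\nabla\xi\ra
=\big(|d\phi|_1-\la U,Td\phi\ra\big)+\tr\big((H-I)AU^T\big).
\end{equation}
The first term on the right is nonnegative if $\|U\|\leq1$, and the second one if
$AU^T$ is symmetric and nonnegative. Finally, if $\|B\|\leq1$, the symmetric
part of $I-B$ is nonnegative and
\begin{equation}\label{eq:contr}
|I-B|^2\leq2\tr(I-B).
\end{equation}

\section{The weighted minimizers}

In this section $g$ is any smooth metric on $M$, and
$b=\big((\Scal_g)_-/n\lambda\big)^{n/2}$. We fix a compact connected smooth
domain $D\subset M$ and an open set $D'$ with closure in the interior of $D$. A
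map in $W^{1,n+1}(D,X)$ is {\sl admissible} if it equals $f_0$ on $\partial D$
and is homotopic to $f_0$ relative to $\partial D$.

\begin{pro}\label{pro:maps}
There is a sequence of admissible maps $f$, each Lipschitz on $D'$, with sections
$U$ of $\mathrm{Hom}(TM,f^*TX)$ and functions $\rho\geq1$ on $D'$, such that
along the sequence:
\begin{enumerate}
\item $\|U\|\leq1$, $AU^T$ is symmetric and nonnegative, and
$|A|_1-\la U,A\ra\to0$ uniformly on $D'$;
\item each $\rho$ is an $L^1$ limit of smooth positive superharmonic functions,
and $\rho\to1$ in $L^1$; moreover $\dv(\rho U)=0$, and $\dv U\to0$ in $L^2(D')$;
\item $\limsup\int_D|A|_1\leq\int_D|df_0|_1$;
\item for every $\chi\in C_c^\infty(D')$,
\[
\int\chi^2(J-b)_+\to0,\qquad
\limsup\int\chi^2\log_+(2J)\,(\Scal_g+Q)\leq0 .
\]
\end{enumerate}
\end{pro}

The weak Harnack inequality \cite[Theorem 8.18]{GT} passes to $L^1$ limits. So,
for almost every $y$ and for small balls well inside $D'$, such a weight
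satisfies
\begin{equation}\label{eq:harnack}
\Big(s^{-n}\int_{B_s(y)}\rho^{\frac n{n-1}}\Big)^{\frac{n-1}n}\leq C\rho(y).
\end{equation}
Here $C$ depends only on $n$ and on the bi-Lipschitz constant of a chart.

We first regularize the trace norm. Fix a smooth even function $w$ with
$w(0)=0$, $w''>0$, and $w'(s)=1-1/s$ for $s\geq2$. For $0<\eps\leq1/(2n)$ and
$L>\sup_D|df_0|$, let
\[
W(A)=\sum_i\eps\,w(\sigma_i/\eps)+L\big(|A|/L-1\big)_+^{n+1},\qquad U=DW(A).
\]
This function increases with each $\sigma_i$, and $AU^T$ is symmetric and
nonnegative. One has $|A|_1\leq2W+1$, and $\sup_A(|A|_1-W)\to0$ when $\eps\to0$
with $L$ fixed. If $|A|\leq L$, then
\[
W\leq|A|_1,\qquad\|U\|\leq1,\qquad\la U,A\ra\geq|A|_1-2n\eps .
\]
If moreover all $\sigma_i\geq2\eps$, and $A=RS$ is the polar decomposition, then
\begin{equation}\label{eq:U}
U=R-\eps RS^{-1}.
\end{equation}

\begin{lemm}\label{lem:W}
$W$ is of class $C^2$ with positive definite Hessian, and for $|B|\leq1$
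\[
|DW(A)[AB]|+|D^2W(A)[AB,AB]|\leq C(n)\,(1+W(A)).
\]
\end{lemm}

\begin{proof}
Let $w_\eps=\eps w(\cdot/\eps)$. The first term of $W$ is
$\frac12\tr w_\eps(\hat A)$, where
$\hat A=\left(\begin{smallmatrix}0&A^T\\A&0\end{smallmatrix}\right)$ has
eigenvalues $\mu_k=\pm\sigma_i$. Its second derivative in a direction $Z$ is
\[
\frac12\sum_{k,l}\frac{w_\eps'(\mu_k)-w_\eps'(\mu_l)}{\mu_k-\mu_l}\,
\hat Z_{kl}^2
\]
in an eigenbasis of $\hat A$, the quotient being a derivative when
$\mu_k=\mu_l$. These quotients are positive. They are at most
$C/\max(|\mu_k|,|\mu_l|)$, because $|w_\eps'|\leq1$ and
$|s\,w_\eps''(s)|\leq C$. For $Z=AB$ one has
$|\hat Z_{kl}|\leq\max(|\mu_k|,|\mu_l|)$. So both derivatives of the first term
are $O(|A|)$. The second term is convex. Its two derivatives along $AB$ are
$O(|A|)$ if $|A|\leq2L$, and $O(W)$ otherwise.
\end{proof}

Let $D_1$ be a compact neighbourhood of $\overline{D'}$ in the interior of $D$.
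Given a smooth function $\nu\geq0$ supported in $D_1$, with $\int\nu=\eta\leq1$,
we define $\rho\geq1$ by
\[
-\Delta\rho=\nu\ \text{ on }D,\qquad\rho=1\ \text{ on }\partial D
\qquad(\Delta=\dv\nabla).
\]
Then $\int(\rho-1)\leq C\eta$. Testing with $1-1/\rho$ shows that
$\psi=\log\rho$ satisfies $\int|\nabla\psi|^2\leq\eta$.

The functional $E_\rho(f)=\int_D\rho\,W(df)$ is coercive on $W^{1,n+1}$, so that
it has an admissible minimizer $f$, and $\dv(\rho U)=0$. For another map $\phi$
and $\xi=\log_f\phi$, Lemma \ref{lem:log} gives
\begin{equation}\label{eq:convex}
W(d\phi)\geq W(Td\phi)\geq W(A)+\la U,Td\phi-A\ra\geq W(A)+\la U,\nabla\xi\ra .
\end{equation}
If $\phi$ is also a minimizer, equality holds throughout. Then $Td\phi=A$ by
strict convexity, and $W(d\phi)=W(A)$. Thus the function $W_\nu=W(df)$ depends
only on $\nu$.

\begin{lemm}\label{lem:key}
One has $\int W_\nu\,\nu\leq C_0$, where $C_0$ does not depend on $\nu,\eps,L$.
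\end{lemm}

\begin{proof}
Let $x^\alpha$ be the coordinates of an isometric embedding of $D$. Then
$\sum\nabla x^\alpha\otimes\nabla x^\alpha=g$ and
$\sum\nabla x^\alpha\otimes\nabla^2x^\alpha=0$. Let $\theta$ be a cut-off
function supported in the interior of $D$ and equal to $1$ near $D_1$, and let
$\Phi_t$ be the flow of $Y_\alpha=\theta\nabla x^\alpha$. We have
\[
E_\rho(f\circ\Phi_t^{-1})=\int(\rho\circ\Phi_t)\,F_\alpha(t),\qquad
F_\alpha(t)=W\big(A\circ(d\Phi_t)^{-1}\big)\,\mathrm{Jac}\,\Phi_t .
\]
By Lemma \ref{lem:W}, $F_\alpha'$ and $F_\alpha''$ are $O(1+W)$ for small $t$.
Since $f$ minimizes,
\[
0\leq\sum_\alpha\int(Y_\alpha Y_\alpha\rho)\,W+2(Y_\alpha\rho)\,F_\alpha'(0)
+\rho\,F_\alpha''(0).
\]
Now $F_\alpha'(0)=W\dv Y_\alpha-DW(A)[A\nabla Y_\alpha]$ is linear in
$\nabla Y_\alpha$, and
\[
\sum Y_\alpha Y_\alpha\rho=-\nu+\theta\la\nabla\theta,\nabla\rho\ra,\qquad
\sum(Y_\alpha\rho)\nabla Y_\alpha=\theta\,d\theta\otimes\nabla\rho .
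\]
On $\supp d\theta$, which is away from $D_1$, we have $|\nabla\rho|\leq C$.
Therefore
\[
\int W\nu\leq C\int\rho\,(1+W)\leq C\int\rho\,(1+|df_0|_1)\leq C_0. \qedhere
\]
\end{proof}

The next step chooses $\nu$ concentrated where $W_\nu$ is largest.

\begin{lemm}\label{lem:lip}
Let $0<\eta\leq1$ and $L\geq2C_0/\eta+2$. There are an admissible map $f$ and a
function $\rho=e^\psi$, an $L^1$ limit of weights of the above kind, such that
$\int_DW(df)\leq\int_D\rho\,|df_0|_1$ and $\int|\nabla\psi|^2\leq\eta$. On $D'$,
one has $|A|<L$, $f\in H^2_{\rm loc}$, and
\begin{equation}\label{eq:EL}
\dv(\rho U)=0,\qquad\dv U=-U\nabla\psi .
\end{equation}
Moreover, for every nonnegative $\Theta\in H^1\cap L^\infty$ compactly supported
in $D'$,
\begin{equation}\label{eq:super}
\int\Theta|\nabla\psi|^2-\la\nabla\psi,\nabla\Theta\ra\leq0 .
\end{equation}
\end{lemm}

\begin{proof}
Let $k_s(x,y)\geq0$ be a smooth approximate identity, supported in
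$\{d(x,y)<s\}$, with $\int k_s(x,y)\,dx=1$. To a probability measure $\mu$ on
$\overline{D'}$ we associate $\nu_\mu=\eta\int k_s(\cdot,y)\,d\mu(y)$, and we set
$F(\mu,\mu')=\int W_{\nu_\mu}\nu_{\mu'}$.

This is weakly continuous in $\mu$. Indeed, if $\mu_i\to\mu$, the weights
converge uniformly. A subsequence of minimizers $f_i$ then converges, uniformly
and weakly in $W^{1,n+1}$, to a minimizer for the limit weight $\rho$, and the
energies converge. For a continuous $\varphi$ with $0\leq\varphi\leq\rho$, both
$\int\varphi W(df_i)$ and $\int(\rho-\varphi)W(df_i)$ are lower semicontinuous.
As their sum converges, each one does.

Ky Fan's inequality \cite{Fa} states that if a function $F$ on the square of a
compact convex set is continuous in its first variable and affine in the second,
then $\sup_{\mu'}F(\mu,\mu')\leq\sup_{\mu'}F(\mu',\mu')$ for some $\mu$. We apply
it, use Lemma \ref{lem:key}, and take Dirac masses for $\mu'$. We obtain a weight
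$\rho_s$ and a minimizer $f_s$ with
\[
\int W(df_s)\,k_s(\cdot,y)\leq C_0/\eta\qquad\text{for all }y\in D'.
\]

Let $s\to0$. Along a subsequence, $f_s\to f$ uniformly and weakly in
$W^{1,n+1}$, and $\log\rho_s\to\psi$ weakly in $H^1$. Also $\rho_s\to\rho$ in
$L^1$ and almost everywhere, since $\Delta\rho_s$ is bounded in $L^1$. Lower
semicontinuity gives the two integral bounds. It gives $W(df)\leq C_0/\eta$ on
$D'$, whence $|A|<L$. It also gives \eqref{eq:super}, from
$\Delta\log\rho_s+|\nabla\log\rho_s|^2\leq0$.

Let $\zeta$ be a Lipschitz section of $f^*TX$ with compact support in $D'$, and
$\phi=\exp_f\zeta$. Let $\chi\geq0$ be a cut-off function in $D'$, equal to $1$
near $\supp\zeta$. By \eqref{eq:convex} and the equation of $f_s$,
\[
\int\chi\rho_s\big(W(d\phi)-W(df_s)\big)\geq
-\int\rho_s\la U_s\nabla\chi,\log_{f_s}f\ra .
\]
The right-hand side tends to zero because $\int\rho_s|U_s|$ is bounded. By
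Egorov's theorem and lower semicontinuity,
$\int\chi\rho\,W(df)\leq\int\chi\rho\,W(d\phi)$. Hence $\dv(\rho U)=0$.

By \eqref{eq:harnack}, mollifiers in a chart are uniformly bounded on
$L^1(\rho\,dv)$, so that they converge strongly there. Both $1/\rho$ and its
gradient belong to this space. We may therefore test the equation with
$\zeta/\rho$, which gives the second half of \eqref{eq:EL}. In charts, this is a
system in divergence form with right-hand side in $L^2$. As $f$ is Lipschitz and
$W$ is uniformly convex on bounded sets, difference quotients show that
$f\in H^2_{\rm loc}$.
\end{proof}

\begin{lemm}\label{lem:schwarz}
Let $\beta>0$ be smooth on $D$. For small $\eps$, the map of Lemma \ref{lem:lip}
satisfies, for all $\chi\in C_c^\infty(D')$,
\[
\int\chi^2\log_+(J/\beta)\,(\Scal_g+Q)\leq C\eps\,\|\chi\|_{C^1}^2,
\]
where $C$ may depend on $L$ and $\beta$ but not on $\eps$.
\end{lemm}

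\begin{proof}
Put $u=\log(J/\beta)$ and $\Theta=\chi^2u_+\in H^1\cap L^\infty$. On $\{u>0\}$
the singular values lie between $L^{1-n}\min\beta$ and $L$. So $u$, $S$ and
$S^{-1}$ are bounded there independently of $\eps$, and \eqref{eq:U} holds for
small $\eps$. Lemma \ref{lem:frame} applies to the polar part $R$, multiplied by
a smooth function of $J$ which vanishes near $0$ and equals $1$ above
$\min\beta$.

The symmetry of $\nabla df$ gives the Piola identity
$\dv(RS^{-1})=-RS^{-1}\nabla\log J$. With \eqref{eq:U} and \eqref{eq:EL}, we find
on $\{u>0\}$
\[
V=-\nabla\psi+\eps S^{-1}(Z-\nabla u),\qquad Z=\nabla\psi-\nabla\log\beta .
\]
Consequently
\begin{align*}
\Theta|V|^2+2\la V,\nabla\Theta\ra\leq{}&
2\big(\Theta|\nabla\psi|^2-\la\nabla\psi,\nabla\Theta\ra\big)
+2\eps^2\Theta\,|S^{-1}(Z-\nabla u)|^2\\
&+2\eps\la S^{-1}(Z-\nabla u),\chi^2\nabla u+2u\chi\nabla\chi\ra .
\end{align*}
The first term has a nonpositive integral by \eqref{eq:super}. For small $\eps$,
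the term $-2\eps\chi^2\la S^{-1}\nabla u,\nabla u\ra$ absorbs all the other
occurrences of $\nabla u$. What is left is at most
$C\eps(\chi^2|Z|^2+|\nabla\chi|^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:maps}]
For the $k$-th map we take $\eta=1/k$, then $L$ as in Lemma \ref{lem:lip}, and a
smooth $\beta$ with $b+1/k\leq\beta\leq b+2/k$. By \eqref{eq:amgm}, $\Scal_g+Q$
has a positive lower bound on $\{J>\beta\}$, independent of $\eps$. Also
$(J-\beta)_+\leq L^n\log_+(J/\beta)$. So Lemma \ref{lem:schwarz}, used with this
$\beta$ and with the constant $1/2$, gives (4) if $\eps$ is chosen last and small
enough. The other assertions follow from Lemma \ref{lem:lip} and the properties
of $W$.
\end{proof}

\section{The flux at infinity and the sign of the mass}

From now on $(M,g)$ is as in the general version of the Theorem. Let
$q=|h|^2+|\nabla h|^2+|\nabla^2h|^2$. Near infinity,
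\begin{equation}\label{eq:lin}
\Scal_g+n\lambda=\dv\UM(h)+\lambda\tr h+O(q),\quad
dv_g=\big(1+\tfrac12\tr h+O(q)\big)dv_0 .
\end{equation}
Between two large values $t'<t$, the expression defining the mass thus changes by
$\int(\chi_t-\chi_{t'})(\Scal_g+n\lambda+O(q))$. So $\mass(g)$ exists in
$(-\infty,+\infty]$.

For a large integer $j$, let $g_j$ be the metric equal to $g$ on $\{r\leq j\}$
and to $g_0+\chi_jh$ elsewhere. Let $b_j$ be the corresponding function $b$, and
\[
\delta_j=\int_M\chi_t\,b_j\,dv_{g_j}-\int_X\chi_t\,dv_0\qquad(t\geq j+1).
\]
By \eqref{eq:lin},
$b\,dv_g-dv_0=\big(-\frac1{2\lambda}\dv\UM(h)+O(q)\big)dv_0$, and the same holds
for $g_j$ with $\chi_jh$ in place of $h$. The form $\UM(\chi_jh)-\chi_j\UM(h)$
is supported in $\{j\leq r\leq j+1\}$. Integrating by parts, we see that
\begin{equation}\label{eq:mass}
\mass(g)=2\lambda\lim_{j\to\infty}\Big(\delta_j+\int\chi_j(1-b)\,dv_g\Big).
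\end{equation}
As $b\leq1$, we have to prove that $\delta_j\geq0$.

We apply Proposition \ref{pro:maps} to $g_j$, with large domains $D'\subset D$.
We put $\xi=\log_{f_0}f$ and $d=|\xi|$, so that $\nabla\xi=TA-H\,df_0$. Near
infinity, let $R_0$ be the polar part of $df_0$ for $g_j$, and
\[
a=|A|_1-\la R_0,TA\ra\geq0 .
\]
In the next two lemmas, the constants depend neither on $j$ nor on the domains,
and the estimates hold far enough in the sequence.

\begin{lemm}\label{lem:energy}
There are $r_1$ and $C$ with $\int_D\ell(d)+\int_{D\cap\{r\geq r_1\}}a\leq C$.
\end{lemm}

\begin{proof}
Let $c=c(\lambda)/2$. Near infinity, $|\dv R_0|\leq C(|h|+|\nabla h|)$. Fix a
smooth $\theta_1:M\to[0,1]$, equal to $1$ outside a compact set $K_0$. We take it
supported so far out that, on its support, $|\dv R_0|\leq c/4$,
$|\nabla r|\leq2$, and the singular values of $df_0$ exceed $1/2$. Put
\[
\theta=\theta_1\min\big(1,e^{c(r-r_1)/8}\big),\qquad\gamma=e^{-cr_1/8}.
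\]
Then $\theta\geq\gamma\theta_1$ and
$|\nabla\theta|\leq\frac c4\theta\,\mathbf 1_{\{r\leq r_1\}}
+C_1\gamma\,\mathbf 1_{K_0}$, with $C_1$ independent of $r_1$.

We integrate \eqref{eq:gap} for the pair $(f_0,f)$ and the section $\theta R_0$.
Since $\xi=0$ on $\partial D$, Proposition \ref{pro:maps} (3) gives
\[
\int(1-\theta)|A|_1+\theta a+c\,\theta\,\ell(d)\ \leq\
C(r_1)+\int\big(\theta|\dv R_0|+|\nabla\theta|\big)\,d .
\]
We have $|\dv R_0|\,d\leq\frac c4\ell(d)+Cq$ and $d\leq\ell(d)+1$. This takes
care of everything but $C_1\gamma\int_{K_0}d$. As $M$ has infinite volume, the
Poincar\'e inequality on a large compact connected domain $K_1\supset K_0$ gives
\[
C_1\int_{K_0}d\leq\frac c4\int_{K_1}\theta_1d+C_2\int_{K_1}|\nabla d| .
\]
Here $|\nabla d|\leq|A|_1+|df_0|_1$. We fix $r_1$ so large that $\theta\leq1/2$
on $K_1$ and $C_2\gamma\leq1/4$. All the terms are then absorbed, and the
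left-hand side is bounded. The Poincar\'e inequality now bounds $\int_{K_1}d$,
while $\theta\geq\gamma$ outside $K_1$.
\end{proof}

\begin{lemm}\label{lem:sup}
There are $d_0,s_0,C>0$ such that $d(x)\leq d_0$ and
$\int_{B_{s_0}(x)}|A|_1\leq C$ whenever $B_1(x)\subset D'$.
\end{lemm}

\begin{proof}
We work in a ball $B$ of small fixed radius around $x$, inside a uniformly
bi-Lipschitz chart, and lift $f,f_0$ to $\widetilde X$. Let $y_0=f_0(x)$ and
$u=\max(1,\mathrm{dist}(f,y_0))$. By Lemma \ref{lem:energy}, $\int_Bu\leq C$. We
test $\dv(\rho U)=0$ with $-\chi u^{p-1}\log_fy_0$, where $p\geq1$ and
$\chi\geq0$ is a cut-off function in $B$. The derivative of $u^{p-1}$ gives a
nonnegative term, because $AU^T\geq0$. With Lemma \ref{lem:log} and
$\la U,A\ra\geq|A|_1-1$, we obtain
\begin{equation}\label{eq:cacc}
\int\rho\chi\,u^{p-1}|A|_1\leq\int\rho\,(\chi+|\nabla\chi|)\,u^p .
\end{equation}
In particular
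$\int\rho|\nabla(\chi u^p)|\leq(p+1)\int\rho(\chi+|\nabla\chi|)u^p$.

Fix $1<\kappa<n/(n-1)$. By \eqref{eq:harnack},
$\int_B\rho(z)|z-y|^{(1-n)\kappa}dz\leq C\rho(y)$. A function $v$ with compact
support in $B$ is bounded by the Riesz potential of $C|\nabla v|$. So Minkowski's
inequality and $\rho\geq1$ give
$(\int\rho|v|^\kappa)^{1/\kappa}\leq C\int\rho|\nabla v|$. Moser's iteration,
with the usual interpolation to lower the exponent, then yields
\[
\sup_{\frac12B}u\leq C\Big(\int_B\rho\,u^{1/n}\Big)^n
\leq C\,\|\rho\|_{L^{n/(n-1)}(B)}^n\int_Bu .
\]
The norm of $\rho$ is bounded by \eqref{eq:harnack}, since $\rho\to1$ in $L^1$.
This bounds $d$, and \eqref{eq:cacc} with $p=1$ bounds $\int|A|_1$.
\end{proof}

A square integrable vector field may well have a nonzero flux at infinity. The
next lemma excludes this for $\xi$. It uses the Einstein condition once more.
Let $N_t=\{|r-t|\leq d_0+3\}$.

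\begin{lemm}\label{lem:flux}
Assume that $N_t$ lies in $\{r>\max(r_1,j+1)\}$, and its $1$-neighbourhood in
$D'$. Then, along the sequence,
\[
\Big|\int\la\xi,\nabla\chi_t\ra\Big|\leq C\int_{N_t}(d^2+a)+o(1),
\]
with $C$ independent of $t$, $j$ and the domains.
\end{lemm}

\begin{proof}
On $N_t$ the metric is $g_0$, $f_0$ is the identity, and $d\leq d_0$. Let $P$ be
parallel transport from $x$ to $f(x)$, and $a'=n-\la U,P\ra\geq0$. Let $\theta$
be a cut-off function in $N_t$, with bounded gradient, equal to $1$ on
$\supp\nabla\chi_t$. We first show that
\begin{equation}\label{eq:quad}
\int\theta^2\big(a'+d^2|A|_1\big)\leq C\int_{N_t}(d^2+a)+o(1).
\end{equation}

Let $\xi'=\log_ff_0$, and let $T'$ be the map which Lemma \ref{lem:log}
associates to it. Thus $T'=P+O(d^2)$ and $\xi'=-T'\xi$. That lemma gives
$\la U,\nabla\xi'\ra\leq\la U,T'\ra-\la U,A\ra$ and $\dv\xi\leq|A|_1-n$. We add
these inequalities, multiply by $\theta^2$ and integrate by parts:
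\[
\int\theta^2\tr(I-U^TT')\leq2\int\theta\,|\nabla\theta|\,|I-U^TT'|\,d+o(1).
\]
With \eqref{eq:contr}, this gives the bound on $a'$.

Next, for a unit vector $e$, the reflection $I-2e\otimes e$ is orthogonal. So
$\tr(TA)-2\la TAe,e\ra\leq|A|_1$, that is $2\la TAe,e\ra\geq-a$. Hence
\[
\dv(d^2\xi)=d^2\big(\tr(TA)-\tr H-2\big)+2\la TA\xi,\xi\ra
\geq d^2\big(|A|_1-2a-C\big).
\]
Integration against $\theta^2$ completes the proof of \eqref{eq:quad}.

We now choose a test section. Let $Y=\nabla\chi_t$. For $x,y\in\widetilde X$,
let $Z(x,y)$ be the value at $y$ of the Jacobi field along the segment $[x,y]$
which has value $Y(x)$ and zero derivative at $x$. We identify the tangent spaces
by parallel transport, and write $\xi=\log_xy$. Then
$Z=Y-\frac12\Rm(Y,\xi)\xi+O(d^3)$. Moving either endpoint in a direction $v$
changes parallel transport by $\frac12\Rm(\xi,v)+O(d^2)$. By the first Bianchi
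identity,
\begin{align*}
\nabla^y_vZ&=\Rm(\xi,Y)v+O(d^2),\\
\nabla^x_vZ&=\nabla_vY+\Rm(\xi,v)Y-\Rm(\xi,Y)v+O(d^2),
\end{align*}
uniformly for $d\leq d_0$. Put $\zeta(x)=Z(x,f(x))$, so that
$\nabla\zeta=\nabla^xZ+\nabla^yZ\circ A$.

As $AU^T$ is symmetric and $\Rm(\xi,Y)$ is skew,
$\la U,\nabla^yZ\circ A\ra=O(d^2|A|_1)$. As $\nabla Y$ is symmetric, and the
symmetric part of $I-P^{-1}U$ is nonnegative with trace $a'$, we have
$\la U,P\nabla Y\ra=\Delta\chi_t+O(a')$. In the curvature terms we may replace
$U$ by $P$ at the cost of $O(a'+d^2)$, by \eqref{eq:contr}. Their trace is
$-\Ric(\xi,Y)$. Altogether
\[
\la U,\nabla\zeta\ra=\Delta\chi_t+\lambda\la\xi,\nabla\chi_t\ra
+O\big(\theta^2(a'+d^2+d^2|A|_1)\big).
\]
The integral of the left-hand side tends to zero since $\dv U\to0$, and
$\int\Delta\chi_t=0$. We conclude with \eqref{eq:quad}.
\end{proof}

\begin{lemm}\label{lem:positive}
One has $\delta_j\geq0$, and therefore $\mass(g)\geq2\lambda\int(1-b)\geq0$.
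\end{lemm}

\begin{proof}
Given an integer $k$, choose $k$ disjoint sets $N_t$ in
$\{r>\max(r_1,j+1)\}$. Choose a regular sublevel set $D''$ of $r$ containing
them, and then $D'$ containing the $1$-neighbourhood of $D''$. By Lemmas
\ref{lem:energy} and \ref{lem:sup}, one of these sets satisfies
$\int_{N_t}(d^2+a)\leq C/k$ along a subsequence.

On $D''$ we have $d\leq d_0$. So the geodesic homotopy from $f_0$ to $f$ keeps
$\partial D''$ away from $\supp\chi_t$. Since $f_0$ has degree one modulo $2$,
$f(D'')$ contains $\supp\chi_t$, and the area formula gives
\[
\int_X\chi_t\leq\int_{D''}\chi_t(f)\,J .
\]
The function $\chi_t(f)-\chi_t(f_0)$ vanishes on $D''\setminus N_t$. On $N_t$ it
equals $\la\xi,\nabla\chi_t\ra+O(d^2)$, and $b_j=1$ there. So Lemma
\ref{lem:flux} yields
\begin{equation}\label{eq:deficit}
\int_{D''}\chi_t(f)\,(b_j-J)\leq\delta_j+C/k+o(1).
\end{equation}
But $\int_{D''}(J-b_j)_+\to0$ by Proposition \ref{pro:maps} (4), and $k$ is
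arbitrary. The second assertion follows from \eqref{eq:mass}.
\end{proof}

\section{The equality case and its consequences}

We now assume that $K<0$ and $\mass(g)=0$. By \eqref{eq:mass} and Lemma
\ref{lem:positive}, $\Scal_g=-n\lambda$ and $\delta_j\to0$. For each $j$ we take
$k=j$ in the last proof, and select a map $f_j$, with its section $U_j$, far
enough in the sequence. On each compact set of $M$, where $g_j=g$ for large $j$,
we may thus assume the following. The maps $f_j$ stay within distance $d_0$ of
$f_0$ and are bounded in $W^{1,1}$. They satisfy assertions (1) and (4) of
Proposition \ref{pro:maps}, the latter for an exhausting sequence of cut-off
functions, and $\dv U_j\to0$ in $L^2$. By \eqref{eq:deficit}, $J_j\to1$ in $L^1$.
After extraction, $\log_{f_0}f_j$ converges almost everywhere; we call $f$ the
limit of the maps.

\begin{lemm}\label{lem:measure}
The singular values of $df_j$ tend to $1$ locally in measure.
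\end{lemm}

\begin{proof}
The negative part of $\log_+(2J_j)(J_j^{2/n}-1)$ tends to zero in
$L^1_{\rm loc}$. So (4) and \eqref{eq:amgm} show that $Q_j\to n\lambda$ locally
in measure. Now, for any map,
\[
Q-n\lambda-2\lambda\log J
=\sum_{i\neq l}|K_{il}|\,\big(\sigma_i\sigma_l-1-\log(\sigma_i\sigma_l)\big),
\]
and $|K|$ has a positive lower bound on compact sets. Thus all the products
$\sigma_i\sigma_l$ tend to $1$, which is enough because $n\geq3$.
\end{proof}

The Lipschitz constants of the $f_j$ are not under control, so that $df_j$ could
still concentrate. We rule this out in the next two lemmas. We work in a small
coordinate ball $B\subset M$, and lift the maps to a compact subset of
$\widetilde X$, embedded in Euclidean space.

\begin{lemm}\label{lem:H1}
Along a subsequence, $U_j$ converges almost everywhere on $B$ to a field of
isometries $R:TM\to f^*TX$. Both $f$ and $R$ belong to $H^1_{\rm loc}(B)$.
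\end{lemm}

\begin{proof}
Let $\Phi_t$ be the flow of a vector field with compact support in $B$. Let
$G_t\geq0$ be the quantity \eqref{eq:gap} for the pair $(f_j,f_j\circ\Phi_t)$ and
the section $U_j$. Lemma \ref{lem:W}, in the limit $\eps\to0$, $L\to\infty$,
shows that
\[
\int_B|d(f_j\circ\Phi_t)|_1+|d(f_j\circ\Phi_{-t})|_1-2|df_j|_1\leq Ct^2 .
\]
As $\dv U_j\to0$, it follows that $\int G_t+G_{-t}\leq Ct^2+o(1)$, uniformly for
small $t$.

By Lemma \ref{lem:measure}, outside a set of measure $o(1)$, $df_j$ is
$o(1)$-close to an isometry $R_1$ at $x$ and to an isometry $R_2$ at
$\Phi_t(x)$. By (1), $U_j$ is $o(1)$-close to the same isometries. Write the
polar decomposition $d\Phi_t=O_tS_t$, where $S_t\geq\frac12$. By Lemma
\ref{lem:log} and \eqref{eq:contr}, at such a point
\[
G_t\geq\tfrac14|R_1-TR_2O_t|^2+c\,|f_j\circ\Phi_t-f_j|^2-o(1).
\]
Here $T$ differs from the Euclidean identity by $O(|f_j\circ\Phi_t-f_j|)$, and
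$O_t$ from the identity of the chart by $O(t)$. The bounded functions
$F_j=(f_j,U_j)$ therefore satisfy
\[
\int_B|F_j\circ\Phi_t-F_j|^2\leq Ct^2+o(1),
\]
uniformly for small $t$. We apply this to cut-offs of the coordinate fields. The
Kolmogorov--Riesz theorem gives compactness in $L^2_{\rm loc}$, and the limit has
difference quotients bounded in $L^2$.
\end{proof}

\begin{lemm}
The map $f$ is an isometry from $M$ onto $X$.
\end{lemm}

\begin{proof}
Let $\chi\geq0$ be a cut-off function in $B$. Let $\phi\in H^1_{\rm loc}$ have
bounded image and equal $f$ on $\supp\nabla\chi$. We test $\dv U_j$ with
$\chi\log_{f_j}\phi$. By Lemma \ref{lem:log},
\begin{equation}\label{eq:min}
\int\chi\,|df_j|_1\leq\int\chi\la U_j,T_j\,d\phi\ra+o(1).
\end{equation}
For $\phi=f$, the right-hand side tends to $\int\chi\la R,df\ra$.

Let $R_j$ be a polar part of $df_j$. Then $R_j\to R$ in measure, so that
$df_j-R_j\to df-R$ as distributions. Moreover
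\[
|df_j-R_j|_1=|df_j|_1-n+2\sum(1-\sigma_i)_+,
\]
and the last sum tends to zero in $L^1$. Lower semicontinuity and \eqref{eq:min}
give
\[
\int\chi\,|df-R|_1\leq\int\chi\la R,df-R\ra .
\]
A matrix whose trace equals its trace norm is symmetric and nonnegative. Hence
$df=RS$ with $S$ symmetric and $S\geq I$.

By \eqref{eq:min} again, $\int\chi|df|_1\leq\int\chi|d\phi|_1$ for all $\phi$ as
above. The trace norm is Lipschitz, and differentiable at the invertible matrix
$df$ with derivative $R$. So $\dv R=0$, and Lemma \ref{lem:frame} gives
$Q\leq n\lambda$. With \eqref{eq:amgm} and $S\geq I$, this forces $S=I$. Thus $f$
is Lipschitz and weakly harmonic, hence smooth, and it is a local isometry.

As $M$ is complete, $f$ is a covering. By Lemma \ref{lem:energy} and Fatou's
lemma, the bounded Lipschitz function $|\log_{f_0}f|$ is square integrable, so
that it tends to zero at infinity. The preimages of a distant point of $X$
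therefore lie in a single small ball, on which $f$ is injective. So the covering
has one sheet.
\end{proof}

This ends the proof of the Theorem in both versions.

\begin{proof}[Proof of the Corollary]
In each case it is enough to show that $\mass(g)\leq0$.

(a) Here $M$ is itself a model, and it is contractible, so that $X$ is asymptotic
to $M$. Exchanging the two metrics changes the sign of the expression defining
the mass, up to $O(\int q\,|\nabla\chi_t|)$, which tends to zero. The Theorem,
applied to the model $M$, gives $-\mass(g)\geq0$.

(b) By the Gauss--Bonnet and signature formulas, the integral of
\[
2|W^-|^2+\tfrac1{24}\Scal^2-\tfrac12|\Ric_0|^2
\]
is unchanged by a compactly supported change of metric; here $W^-$ is the
anti-self-dual Weyl tensor and $\Ric_0$ the trace-free Ricci tensor. We compare
$g_j$ with $g_0$, for which both vanish. For $g_j$ we have
$\int|\Ric_0|^2\to0$ and $\Scal^2=16\lambda^2b_j$. Hence
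$\limsup\delta_j\leq0$, and \eqref{eq:mass} concludes since $b=1$.

(c) The first term of the mass tends to zero. Let $n=2m$ and let $\omega$ be the
symplectic form of $g$. Then $\omega^m-f_0^*\omega_0^m=d(\alpha\wedge\Omega)$ for
a bounded form $\Omega$. So the difference of the volumes is
$O(\int|\alpha|\,|\nabla\chi_t|)$, which tends to zero as well.
\end{proof}

\end{document}
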